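\documentclass{article}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{conj}{Conjecture}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\restatedname}{}
\newtheorem*{restated}{\restatedname}
\newenvironment{restate}[1]
  {\renewcommand{\restatedname}{Theorem \ref{#1}}\begin{restated}}{\end{restated}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\PB}{\mathbf{P}^1_K}
\newcommand{\HB}{\mathbf{H}_K}
\newcommand{\PK}{\mathbb{P}^1(K)}
\newcommand{\D}{\mathcal{D}}
\newcommand{\J}{\mathcal{J}_R}
\newcommand{\Jh}{\widehat{\mathcal{J}}_R}
\newcommand{\F}{\mathcal{F}_R}
\newcommand{\T}{\mathcal{T}}
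\newcommand{\dir}[1]{\overrightarrow{#1}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\rf}{\operatorname{Fix}_{>1}}
\newcommand{\nas}{\operatorname{NAS}}

\title{Counting bridges and the equidistribution of repelling points\\
for all non-archimedean rational functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $R$ be a rational function of degree $d\geq 2$ over an algebraically closed, complete, nontrivially valued non-archimedean field. We show that the repelling fixed points of $R^n$ in the Berkovich projective line, counted with their local degrees, number $d^n$ up to an error of at most $10dn^2$, and that they equidistribute to the equilibrium measure. This proves a conjecture of Favre and Rivera-Letelier. The convergence is uniform on disks and points, at an exponential rate that depends only on $d$ and is best possible. The proof compares repelling points with Bottiglione's measure on non-attracting subtrees. The difference is controlled by certain periodic directions, called ``bridges,'' which we confine to a tree with $O(dn)$ endpoints. When $R$ is defined over a discretely valued field, we also show that the error in the count is periodic in $n$, and that all but finitely many indifferent Fatou components are disks.
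\end{abstract}

{\renewcommand{\thefootnote}{}\footnotetext{\textbf{2020 Mathematics Subject Classification:} 37P50, 37P05.}}

\section{Introduction}

\paragraph{Background and motivation.}
Throughout, $K$ is an algebraically closed field, complete for a nontrivial non-archimedean absolute value, and $R\in K(z)$ has degree $d\geq2$. We assume nothing about the characteristic of $K$ or of its residue field. The function $R$ acts on the Berkovich projective line $\PB$, where its iterated preimages are asymptotically distributed according to the equilibrium measure $\nu_R$ \cite{FRL10}. A fixed point in $\PK$ is \emph{repelling} if its multiplier has absolute value greater than $1$. A fixed point $x$ in $\HB=\PB\smallsetminus\PK$ is \emph{repelling} if its local degree $\deg_Rx$ is at least $2$. Write $\rf(R)$ for the set of repelling fixed points, and put
\[
\sigma_R=\sum_{x\in\rf(R)}(\deg_Rx)\,\delta_x .
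\]
Favre and Rivera-Letelier asked in \cite[Question 1]{FRL10} whether repelling periodic points equidistribute, and later gave the question the following form.

\begin{conj}[{\cite[Conjecture 1]{FRL26}}]
The measures $d^{-n}\sigma_{R^n}$ converge weakly to $\nu_R$.
\end{conj}

Over $\mathbb C$, one may discard the non-repelling cycles because there are only finitely many. Over $K$ there can be infinitely many, and there may be no repelling cycle in $\PK$ at all. Bottiglione \cite{Bot26} found a substitute for the set of all periodic points. He considers the set $\nas(R)$ of \emph{non-attracting subtrees}, the connected components of the set of non-attracting fixed points. For $\alpha\in\HB$ he defines
\begin{equation}\label{eq:tau}
\tau_R^\alpha=\sum_{\Gamma\in\nas(R)}\Big(\delta_{r_\Gamma(\alpha)}+\sum_{x\in\Gamma}(\deg_Rx-1)\,\delta_x\Big),
\end{equation}
where $r_\Gamma$ is the retraction onto $\Gamma$. He proves that $\tau^\alpha_R$ has mass $d$ and that $d^{-n}\tau^\alpha_{R^n}\to\nu_R$. This reduces the conjecture to estimating $\tau^\alpha_{R^n}-\sigma_{R^n}$, a problem he leaves open in general. The difference comes from subtrees with no repelling point, and from subtrees with a repelling point other than $r_\Gamma(\alpha)$.

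The conjecture is immediate for maps with potential good reduction, and is proved in \cite{FRL26} for affine Bernoulli maps. It is proved in \cite{Bot26} for polynomials and, using \cite[Th\'eor\`eme B]{FRL26}, for maps with Lyapunov exponent $L(R)>0$. By \cite[Th\'eor\`eme C]{FRL26} these cases include all tame maps. For maps with connected Julia set, \cite{Bot26} derives the conjecture from the additional hypothesis $\sigma_{R^n}(\PB)\sim d^n$. The identity $\sigma_R(\PB)=d$ for polynomials is also due to Rivera-Letelier; see \cite[\S4]{FP26}. To our knowledge, even the asymptotic count was open for general wildly ramified maps with $L(R)\leq0$.

\paragraph{Main results.}
We show that the difference between the two measures grows at most quadratically in $n$. Here $\|\cdot\|$ denotes total variation.

\begin{theorem}\label{thm:count}
For all $\alpha\in\HB$ and $n\geq1$ we have $\|\tau^\alpha_{R^n}-\sigma_{R^n}\|\leq10dn^2$. In particular,
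\[
\Big|\sum_{x\in\rf(R^n)}\deg_{R^n}x\ -\ d^n\Big|\leq10dn^2 .
\]
\end{theorem}

Any bound depending only on $d$ and $n$ must grow at least linearly in each of them (Example~\ref{ex:lower}). The proof rests on counting \emph{bridges}: periodic directions of degree one that start at a Julia point and point towards another. Every cycle of bridges passes through one fixed finite tree, and the union of the first $n$ images of that tree has only $O(dn)$ endpoints. A cycle of bridges based at repelling points must moreover point out of the ramification locus somewhere. By a theorem of Faber \cite{Fab13}, such a tree offers only $O(dn)$ places to do so.

Together with \cite[Theorem 2]{Bot26}, Theorem~\ref{thm:count} already gives the conjecture. We prove a sharp quantitative form. A \textbf{sector at} $\alpha\in\PB$ is a union of any family of connected components of $\PB\smallsetminus\{\alpha\}$, with or without the point $\alpha$. Open disks, closed disks and points are sectors. Put
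\[
\kappa=\max\{d-1,\sqrt2\}<d .
\]

\begin{theorem}\label{thm:equi}
For every sector $A$ and every $n\geq1$,
\[
\big|\sigma_{R^n}(A)-d^n\nu_R(A)\big|\leq\tfrac32\kappa^n+10dn^2 .
\]
In particular $d^{-n}\sigma_{R^n}\to\nu_R$ weakly, so the conjecture holds for every $K$ and every $R$.
\end{theorem}

For no $d$ and no $K$ can $\kappa$ be replaced by a smaller number, even if the constants are allowed to depend on $R$ (Example~\ref{ex:sharp}). The uniformity of the estimate has the following consequence.

\begin{theorem}\label{thm:exact}
Suppose that $R$ does not have potential good reduction, and let $\sigma_n^*$ be the restriction of $\sigma_{R^n}$ to the points of exact period $n$. Then $d^{-n}\sigma^*_n\to\nu_R$ weakly. Moreover, $R$ has a repelling cycle of every exact period $n\geq N(d)$, where $N(d)$ depends only on $d$.
\end{theorem}

When $L(R)>0$, the repelling points in $\HB$ are negligible \cite[Theorem 5]{Bot26}. For negative exponent the roles are reversed.

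\begin{theorem}\label{thm:lyap}
If $-\infty\leq L(R)<0$, then $\#(\rf(R^n)\cap\PK)=o(d^n)$, and the restrictions of $d^{-n}\sigma_{R^n}$ to $\HB$ converge weakly to $\nu_R$.
\end{theorem}

Over a discretely valued field there turn out to be only finitely many bridges. This is an analogue of Fatou's finiteness theorem, and it applies for instance to every $R\in\overline{\mathbb Q}_p(z)$.

\begin{theorem}\label{thm:discrete}
Suppose that the coefficients of $R$ lie in a subfield of $K$ with discrete value group.
\begin{enumerate}[(a)]
\item All but finitely many indifferent Fatou components of $R$ are disks.
\item The norm $\|\tau^\alpha_{R^n}-\sigma_{R^n}\|$ is bounded independently of $n$ and $\alpha$, and $\sigma_{R^n}(\PB)-d^n$ is a periodic function of $n$.
\item There are integers $m_q$, almost all zero, such that
\[
\exp\sum_{n\geq1}\sigma_{R^n}(\PB)\frac{t^n}{n}=\frac1{1-dt}\prod_{q\geq1}(1-t^q)^{m_q}.
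\]
\end{enumerate}
\end{theorem}

The survey \cite{B+19} asks whether a rational function can have infinitely many cycles of indifferent components that are not disks. Part (a) answers this negatively for maps defined over a discretely valued field. We do not know whether Theorem~\ref{thm:discrete} holds without that hypothesis.

\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} collects notation and the results we quote. In Section~\ref{sec:bridges} we count bridges and prove Theorem~\ref{thm:count}. In Section~\ref{sec:equi} we bound the local degrees of iterates (Section~\ref{sec:degrees}), prove Theorem~\ref{thm:equi} (Section~\ref{sec:repelling}), and prove Theorems~\ref{thm:exact}, \ref{thm:lyap} and~\ref{thm:discrete} (Section~\ref{sec:refine}).

\section{Preliminaries}\label{sec:prelim}

General references for this section are \cite{BR10} and \cite{Ben19}. The letter $S$ denotes a rational function of degree at least $2$. In applications it will be an iterate of $R$.

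\subsection{Directions, disks, and finite subgraphs}

The space $\PB$ is compact, Hausdorff and locally connected, and any two points $x,y$ are joined by a unique segment $[x,y]$. A subset is connected exactly when it contains the segment between any two of its points. Hence any intersection of connected sets is connected. We write $r_X$ for the retraction onto a nonempty closed connected set $X$, and $\varrho$ for the path distance on $\HB$. The point associated with the closed disk of center $a$ and radius $r$ is $\zeta(a,r)$. We reserve the letter $\beta$ for the Gauss point $\zeta(0,1)$.

The \textbf{directions} $v$ at a point $x$ index the components $\D(v)$ of $\PB\smallsetminus\{x\}$, and $x$ is the \textbf{base point} of $v$. The sets $\D(v)$ are the \textbf{open disks}, and they generate the topology. A point of $\PK$ has only one direction. We write $\dir{xy}$ for the direction at $x$ whose disk contains $y$, and call $[x,y]$ an \textbf{initial segment} of that direction. A direction $v$ at $x$ is \textbf{tangent} to a connected set $X$ if $x\in X$ and $\D(v)\cap X\neq\varnothing$.

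The smallest connected set containing $P$ is denoted by $\spn P$. A \textbf{finite subgraph} is the span of a nonempty finite subset of $\HB$. The valence $\operatorname{val}(x)$ of a point of a connected set is the number of tangent directions at $x$. \textbf{Endpoints} have valence $1$ and \textbf{branch points} have valence at least $3$. A finite tree that is spanned by at most $\ell$ points and is not a single point has at most $\ell$ endpoints. By Euler's formula it satisfies
\begin{equation}\label{eq:euler}
\sum_x\max\{\operatorname{val}(x)-2,0\}\leq\ell-2 .
\end{equation}

\subsection{The action of a rational function}

The map $S:\PB\to\PB$ is continuous and open, and preserves both $\PK$ and $\HB$. It sends directions at $x$ to directions at $S(x)$. The local degrees $\deg_Sx$ of points and $\deg_Sv$ of directions are positive integers, multiplicative under composition. The measure $S^*\delta_y=\sum_{S(x)=y}(\deg_Sx)\delta_x$ has mass $\deg S$. For a Radon measure $\mu$ and an open or closed set $A$, we have $S^*\mu(A)=\int S^*\delta_y(A)\,d\mu(y)$.

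\begin{lemma}\label{lem:action}
Let $v$ be a direction at $x\in\PB$.
\begin{enumerate}[(a)]
\item For each direction $w$ at $S(x)$, the degrees of the directions at $x$ that map to $w$ add up to $\deg_Sx$.
\item Some initial segment $[x,y]$ of $v$ is mapped homeomorphically onto an initial segment of $S(v)$, with lengths multiplied by $\deg_Sv$, and with $\deg_S$ equal to $\deg_Sv$ on $(x,y)$.
\item There is an integer $s_S(v)\geq0$ such that, for all $y\in\PB$,
\[
S^*\delta_y(\D(v))=s_S(v)+(\deg_Sv)\,\mathbf 1_{\D(S(v))}(y).
\]
In particular, if $S(\D(v))$ omits a point, then $s_S(v)=0$ and $S(\D(v))=\D(S(v))$.
\end{enumerate}
\end{lemma}

These facts go back to Rivera-Letelier. See \cite[Chapter 7]{Ben19} and \cite[Chapter 9]{BR10} for (a) and (b), and \cite[Proposition 3.10]{Fab13} for (c). By (a), the map on directions at $x$ is surjective, and it is bijective if $\deg_Sx=1$. By (b), if $X,X'$ are connected and $S(X)\subset X'$, then $S$ sends directions tangent to $X$ to directions tangent to $X'$. By compactness, a finite subgraph other than a point is a finite union of segments as in (b). Hence the image of a finite subgraph is a finite subgraph.

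\begin{thm}[{\cite[Theorem A]{Fab13}}]\label{thm:faber}
The ramification locus $\{x\in\PB:\deg_Rx\geq2\}$, which is a closed set, has at most $d-1$ connected components.
\end{thm}

\subsection{Fixed points and non-attracting subtrees}

A fixed point of $S$ in $\PK$ is attracting, indifferent or repelling according as its multiplier has absolute value $<1$, $=1$ or $>1$. A fixed point in $\HB$ is indifferent if its local degree is $1$, and repelling otherwise. Indifferent fixed points have local degree $1$, and so do repelling fixed points in $\PK$.

\begin{lemma}\label{lem:fixed}
Suppose that $S$ fixes a direction $v$ at $x$. If $x\in\HB$, then $S$ is the identity on some initial segment of $v$ if and only if $\deg_Sv=1$. If $x\in\PK$, this happens if and only if $x$ is indifferent.
\end{lemma}

\begin{proof}
The first case follows from Lemma~\ref{lem:action}(b). In the second, take $x=0$ and let $cz^k$ be the leading term of $S$ at $0$. Then $S(\zeta(0,r))=\zeta(0,|c|r^k)$ for small $r$.
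\end{proof}

The next statement is the input we need from \cite{Bot26}.

\begin{thm}[Bottiglione]\label{thm:bot}
The non-attracting subtrees of $S$ are closed. For $\alpha\in\HB$, the measure $\tau_S^\alpha$ of \eqref{eq:tau} has finite support and mass $\deg S$, and $\tau^\alpha_S(A)=S^*\delta_\alpha(A)$ for every sector $A$ at $\alpha$.
\end{thm}

\begin{proof}
Only the last assertion is not stated explicitly in \cite[Lemma 3.3 and Theorem 1]{Bot26}. In \cite[\S3.2]{Bot26} a function $T$ is constructed with Laplacian $\Delta T=\tau_S^\alpha-(\deg S)\delta_\alpha$. By \cite[Proposition 3.9]{Bot26}, each direction $v$ at $\alpha$ has an initial segment $[\alpha,\xi]$ on which $T$ is affine with slope $m=S^*\delta_\alpha(\D(v))$. Hence $(r_{[\alpha,\xi]})_*\Delta T=m(\delta_\xi-\delta_\alpha)$. The preimage of $(\alpha,\xi]$ under the retraction is $\D(v)$, so $\tau^\alpha_S(\D(v))=m$. Thus the finitely supported measures $\tau^\alpha_S$ and $S^*\delta_\alpha$ agree on each $\D(v)$. Since they have the same mass, they agree on all sectors at $\alpha$.
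\end{proof}

\subsection{Dynamics of a rational function}

We use the following results from \cite{FRL10}. For every $y\in\HB$ we have $d^{-n}(R^n)^*\delta_y\to\nu_R$. The probability measure $\nu_R$ is invariant and ergodic, and $R^*\nu_R=d\nu_R$. Its support is the \textbf{Julia set} $\J$, whose complement is the \textbf{Fatou set} $\F$. Both sets are completely invariant. If $R$ has potential good reduction, then $\J$ is a single fixed point of $\HB$, of local degree $d$. Otherwise $\nu_R$ has no atoms, and so no fixed point in $\HB$ has local degree $d$.

\begin{lemma}\label{lem:omit}
Let $U$ be open and $k\geq1$. If some $y\in\HB$ belongs to none of the sets $R^{kn}(U)$, $n\geq1$, then $U\subset\F$.
\end{lemma}

\begin{proof}
We have $\nu_R(U)\leq\liminf_n d^{-kn}(R^{kn})^*\delta_y(U)=0$.
\end{proof}

\begin{prop}[{\cite[Theorem 8.7]{Ben19}}]\label{prop:julia}
Let $x$ be fixed by $S=R^n$. If $x$ is repelling, then $x\in\J$. If $x\in\J\cap\HB$ is indifferent, then some direction $w$ at $x$ is not periodic and satisfies $S(\D(w))=\PB$.
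\end{prop}

A component of $\F$ is \textbf{indifferent} if some iterate of $R$ maps it onto itself with degree one. By Rivera-Letelier's classification, its boundary is then a finite set of periodic points in $\J\cap\HB$; see \cite{RL03} and \cite[Chapter 9]{Ben19}. We use this only for Theorem~\ref{thm:discrete}(a).

\section{Bridges and the number of repelling points}\label{sec:bridges}

\subsection{A slowly growing family of finite subgraphs}

Put $Z=R^{-1}(\beta)$, a set of at most $d$ points of $\HB$, and let
\[
\Sigma=\spn Z,\qquad \Sigma_0=\spn(Z\cup\{\beta\}).
\]
By Lemma~\ref{lem:action}(c), every direction $v$ satisfies
\begin{equation}\label{eq:good}
\D(v)\cap Z=\varnothing\quad\Longrightarrow\quad R(\D(v))=\D(R(v))\not\ni\beta .
\end{equation}

\begin{lemma}\label{lem:avoid}
Let $y\in\HB$ be fixed by $R^n$, and suppose that its orbit under $R$ avoids $\Sigma_0$. Then $R^n$ fixes $\dir{y\beta}$, and $\D(v)\subset\F$ for every other direction $v$ at $y$.
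\end{lemma}

\begin{proof}
Let $x\notin\Sigma_0$. Then $Z\subset\D(\dir{x\beta})$, so \eqref{eq:good} applies to every direction $v\neq\dir{x\beta}$ at $x$. In particular $R(v)\neq\dir{R(x)\beta}$. By surjectivity, $R(\dir{x\beta})=\dir{R(x)\beta}$. Applying this along the orbit of $y$ gives the first assertion. It also shows that no forward image of $\D(v)$ contains $\beta$ when $v\neq\dir{y\beta}$, so Lemma~\ref{lem:omit} gives the second.
\end{proof}

\begin{lemma}\label{lem:folds}
There is a set $E\subset\HB$ of at most $d-1$ points with $R(\Sigma)=\spn(E\cup\{\beta\})$.
\end{lemma}

\begin{proof}
The finite subgraph $R(\Sigma)$ contains $\beta$. Let $E$ be the set of its endpoints other than $\beta$. We may assume that $E\neq\varnothing$. For each $y\in E$ choose $x_y\in\Sigma$ with $R(x_y)=y$. These points are not in $Z$, so they are not endpoints of $\Sigma$. Removing them all therefore cuts $\Sigma$ into at least $\#E+1$ components, each of them infinite. It suffices to show that each such component $C$ meets $Z$.

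The set $U=\bigcap_{y\in E}\D(\dir{y\beta})$ is open and connected, and $U\cap R(\Sigma)=R(\Sigma)\smallsetminus E$. Since $R$ has finite fibers, there is $x\in C$ with $R(x)\in U$. Let $W$ be the component of $R^{-1}(U)$ containing $x$. It is open and closed in $R^{-1}(U)$, and $R:R^{-1}(U)\to U$ is an open and closed map. Hence $R(W)=U$, and $W$ contains a point $z\in Z$. The segment $[x,z]$ lies in $W\cap\Sigma$, so it contains none of the points $x_y$. Thus $z\in C$.
\end{proof}

\begin{prop}\label{prop:growth}
There are finite subgraphs $\Sigma_0\subset\Sigma_1\subset\Sigma_2\subset\cdots$ such that $R(\Sigma_k)\subset\Sigma_{k+1}$ and $\Sigma_k$ is spanned by at most $(k+1)d+1$ points.
\end{prop}

\begin{proof}
Define
\[
P_0=\{\beta\},\qquad P_{k+1}=\{\beta\}\cup E\cup R(P_k),\qquad \Sigma_k=\spn(Z\cup P_k).
\]
By induction $P_k\subset P_{k+1}$ and $\#P_k\leq kd+1$. It remains to locate $R(\Sigma_k)$.

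The subgraph $\Sigma_k$ is the union of $\Sigma$ and the segments $[x,r_\Sigma(x)]$ with $x\in P_k$. We have $R(\Sigma)\subset\Sigma_{k+1}$ by Lemma~\ref{lem:folds}. Let $x\in P_k\smallsetminus\Sigma$ and $y\in(x,r_\Sigma(x)]$. The disk $\D(\dir{yx})$ is disjoint from $\Sigma$. By \eqref{eq:good}, its image is an open disk with boundary point $R(y)$ that contains $R(x)$ but not $\beta$. Therefore $R(y)\in[R(x),\beta]\subset\Sigma_{k+1}$.
\end{proof}

From now on, $\Sigma_k$ denotes the subgraph constructed in this proof.

\subsection{Counting bridges}

\begin{defn}
A \textbf{bridge} is a direction $v$ at a point $x\in\J\cap\HB$ such that $\D(v)\cap\J\neq\varnothing$ and, for some $q\geq1$,
\[
R^q(v)=v,\qquad\deg_{R^q}v=1 .
\]
The least such $q$ is the \textbf{period} of $v$. The bridge is \textbf{ramified} if $\deg_{R^q}x\geq2$, that is, if $x$ is a repelling periodic point.
\end{defn}

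If $v$ is a bridge of period $q$, then so is $R(v)$. Indeed, if $\D(R(v))$ were contained in $\F$, then by Lemma~\ref{lem:action}(c) its image under $R^{q-1}$ would be $\D(v)$, which meets $\J$. The other conditions follow from the multiplicativity of degrees, which also shows that $R(v)$ is ramified when $v$ is. So bridges come in cycles.

\begin{lemma}\label{lem:visit}
Every cycle of bridges contains a direction tangent to $\Sigma_0$. Consequently, a bridge of period $q$ is tangent to $\Sigma_{q-1}$.
\end{lemma}

\begin{proof}
Let $v$ be a bridge at $x$ of period $q$, and choose $z\in\D(v)\cap\J$. If $y\in(x,z)$ is close enough to $x$, then $R^q(y)=y$ by Lemma~\ref{lem:fixed}, and $R^i(y)\in\D(R^i(v))$ for $0\leq i<q$.

Suppose that no $R^i(v)$ is tangent to $\Sigma_0$. Then for each $i$, either $R^i(x)$ lies outside the closed set $\Sigma_0$, or $\D(R^i(v))$ is disjoint from $\Sigma_0$. In both cases $R^i(y)\notin\Sigma_0$ for $y$ close to $x$. By Lemma~\ref{lem:avoid}, at most one component of $\PB\smallsetminus\{y\}$ meets $\J$. This is absurd, since $y$ separates the Julia points $x$ and $z$. The second assertion now follows from Proposition~\ref{prop:growth}.
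\end{proof}

Call a direction $v$ at $x$ an \textbf{exit} if $\deg_Rx\geq2$ and $\deg_Rv=1$. By the multiplicativity of degrees, every cycle of ramified bridges contains an exit.

\begin{prop}\label{prop:cycles}
There are at most $(n+2)d-3$ cycles of ramified bridges of period at most $n$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:visit}, each such cycle contains an exit tangent to $\Sigma_{n-1}$. Distinct cycles are disjoint, so it is enough to count these exits. We may assume that there is at least one.

By Theorem~\ref{thm:faber}, the ramification locus meets $\Sigma_{n-1}$ in disjoint closed connected sets $C_1,\dots,C_c$ with $c\leq d-1$. An exit tangent to $\Sigma_{n-1}$ is based in some $C_i$, and by Lemma~\ref{lem:action}(b) it is not tangent to $C_i$. Contract each $C_i$ to a point. We obtain a finite tree, spanned by at most $nd+1$ points, in which our exits become distinct directions at $c$ marked points. By \eqref{eq:euler}, the valences of the marked points add up to at most
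\[
2c+(nd+1)-2\leq(n+2)d-3 .\qedhere
\]
\end{proof}

Let $b_n$ be the number of ramified bridges fixed by $R^n$. A cycle of period $q$ contributes $q$ to $b_n$ if $q\mid n$, and nothing otherwise. Its contribution to $\frac12(b_n+b_{2n})$ is therefore at most $n$, and is zero unless $q\mid2n$. Hence
\begin{equation}\label{eq:bn}
b_n\leq n\big((n+2)d-3\big),\qquad \tfrac12(b_n+b_{2n})\leq n\big((2n+2)d-3\big).
\end{equation}

\subsection{Counting repelling points}

Let $\alpha\in\HB$. Among the points $r_\Gamma(\alpha)$ with $\Gamma\in\nas(R^n)$, let $I_n^\alpha$ be the set of those that are indifferent. Let $Q^\alpha_n$ be the set of repelling fixed points of $R^n$ that are not of the form $r_\Gamma(\alpha)$. From \eqref{eq:tau} we get
\begin{equation}\label{eq:diff}
\tau^\alpha_{R^n}-\sigma_{R^n}=\sum_{y\in I^\alpha_n}\delta_y-\sum_{x\in Q^\alpha_n}\delta_x .
\end{equation}
Fixed points in $\HB$ are never attracting. So for $x\in\Gamma\in\nas(R^n)$ we have
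\begin{equation}\label{eq:top}
x\neq r_\Gamma(\alpha)\iff x\neq\alpha\text{ and $R^n$ is the identity on an initial segment of }\dir{x\alpha}.
\end{equation}

\begin{lemma}\label{lem:Q}
At most one point $x\in\J\smallsetminus\{\alpha\}$ satisfies $\D(\dir{x\alpha})\subset\F$. If $x\in Q_n^\alpha$ is not this point, then $\dir{x\alpha}$ is a ramified bridge fixed by $R^n$. In particular $\#Q^\alpha_n\leq1+b_n$.
\end{lemma}

\begin{proof}
If $x$ and $x'$ both have the stated property, then $x'\notin\D(\dir{x\alpha})$, so $x\in[x',\alpha]$. Symmetrically $x'\in[x,\alpha]$, and so $x=x'$. If $x\in Q_n^\alpha$, then $x\in\J$. By \eqref{eq:top} and Lemma~\ref{lem:fixed}, $x$ lies in $\HB$ and $R^n$ fixes $\dir{x\alpha}$ with degree one.
\end{proof}

A point of $I_n^\beta$ need not lie in $\J$. We recover it from another point that we are able to count.

\begin{lemma}\label{lem:I}
Let $S=R^n$ and $y\in I^\beta_n$. Then $y$ is the midpoint of $[x,S(x)]$ for some $x\in\HB$ that is fixed by $S^2$ and satisfies one of the following:
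\begin{enumerate}[(a)]
\item $x=\beta$;
\item $S(x)\neq x$, and $x$ is the base point of a ramified bridge fixed by $S^2$;
\item $x$ is a branch point of $\Sigma_{3n-1}$, and its orbit under $R$ meets $\Sigma_0$.
\end{enumerate}
In particular $\#I_n^\beta\leq3dn+\frac12(b_{2n}-b_n)$.
\end{lemma}

\begin{proof}
If $y=\beta$, take $x=\beta$. Otherwise put $u=\dir{y\beta}$. Since $y$ is indifferent, \eqref{eq:top} and Lemma~\ref{lem:fixed} give $S(u)\neq u$. So $y$ has more than one direction, and lies in $\HB$. By Lemma~\ref{lem:avoid}, $R^j(y)\in\Sigma_0$ for some $1\leq j\leq n$. Therefore $y=R^{n-j}(R^j(y))\in\Sigma_{n-1}$, and
\[
[y,\beta]\subset\Sigma_{n-1}.
\]

Let $[y,x]$ be the longest subsegment of $[y,\beta]$ starting at $y$ on which $S^2$ is the identity; possibly $x=y$. The map $S$ is injective on $[y,x]$. Every direction tangent to $[y,x]$ has degree one for $S^2$, hence for $S$. So $S$ maps $[y,x]$ isometrically onto $[y,S(x)]$. If $x\neq y$, these two segments leave $y$ in the distinct directions $u$ and $S(u)$. In all cases $y$ is the midpoint of $[x,S(x)]$. If $x=\beta$ we have (a), so assume that $x\neq\beta$.

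Suppose first that $\deg_{S^2}x\geq2$. Then $x\neq y$, and $x$ and $S(x)$ are distinct points of $\J$. The direction $\dir{xy}$ is fixed by $S^2$ with degree one, and its disk contains $S(x)$. This gives (b).

Suppose now that $\deg_{S^2}x=1$, and put $u'=\dir{x\beta}$. By Lemma~\ref{lem:fixed} and the maximality of $[y,x]$, we have $S^2(u')\neq u'$. So the orbit of $x$ meets $\Sigma_0$ by Lemma~\ref{lem:avoid}. If $x=y$, then $S$ permutes the directions at $x$, and $u'$, $S(u')$, $S^2(u')$ are distinct. If $x\neq y$, then $S^2$ permutes the directions at $x$ and fixes $\dir{xy}$, so $\dir{xy}$, $u'$, $S^2(u')$ are distinct. In both cases, each of the three directions is the image of a direction tangent to $\Sigma_{n-1}$ under at most $2n$ iterations of $R$. All three are therefore tangent to $\Sigma_{3n-1}$, which gives (c).

It remains to count. Case (a) accounts for at most one point $y$. In case (b), the bridge belongs to a cycle of length two for $S$, and $y$ is the midpoint between the two base points of that cycle. There are $\frac12(b_{2n}-b_n)$ cycles of ramified bridges of length two for $S$. Finally, $\Sigma_{3n-1}$ is spanned by at most $3nd+1$ points, so it has at most $3nd-1$ branch points by \eqref{eq:euler}.
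\end{proof}

\begin{restate}{thm:count}
For all $\alpha\in\HB$ and $n\geq1$ we have $\|\tau^\alpha_{R^n}-\sigma_{R^n}\|\leq10dn^2$. In particular $|\sigma_{R^n}(\PB)-d^n|\leq10dn^2$.
\end{restate}

\begin{proof}
By \eqref{eq:diff} and Theorem~\ref{thm:bot},
\begin{equation}\label{eq:mass}
\sigma_{R^n}(\PB)-d^n=\#Q_n^\alpha-\#I_n^\alpha .
\end{equation}
The left side does not depend on $\alpha$. Comparing with $\alpha=\beta$ gives $\#I^\alpha_n\leq\#Q_n^\alpha+\#I_n^\beta$, and hence
\begin{equation}\label{eq:tv}
\|\tau^\alpha_{R^n}-\sigma_{R^n}\|=\#I^\alpha_n+\#Q_n^\alpha\leq2\,\#Q_n^\alpha+\#I_n^\beta .
\end{equation}
By Lemmas~\ref{lem:Q} and~\ref{lem:I} and by \eqref{eq:bn}, this is at most
\[
2+3dn+b_n+\tfrac12(b_n+b_{2n})\leq3dn^2+7dn+2-6n\leq10dn^2 .\qedhere
\]
\end{proof}

\begin{ex}\label{ex:lower}
Let $n\geq2$ be invertible in the residue field, let $\lambda$ be a primitive $n$-th root of unity, and let $0<|a|<1$. The quadratic map $R(z)=\lambda z+a^2/(z-1)$ sends $\zeta(\lambda^i,r)$ to $\zeta(\lambda^{i+1},r)$ for $|a|\leq r\leq1$. Since $(R(1+aw)-\lambda)/a=\lambda w+1/w$, its local degree at $\zeta(1,|a|)$ is $2$. So the $n$ points $\zeta(\lambda^i,|a|)$ are repelling fixed points of $R^n$ in a single non-attracting subtree. Hence $\|\tau^\alpha_{R^n}-\sigma_{R^n}\|\geq n-1$ for every $\alpha$. Similarly, Rumely's maps discussed in \cite[Example 3.12]{Bot26} have $d-1$ repelling fixed points in one subtree, so they satisfy $\|\tau_R^\alpha-\sigma_R\|\geq d-2$.
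\end{ex}

\section{Equidistribution}\label{sec:equi}

\subsection{Local degrees on the hull of the Julia set}\label{sec:degrees}

Let $\Jh$ be the complement of the union of all open disks contained in $\F$. It contains $\J$. It is connected, because the complement of an open disk is connected. By Lemma~\ref{lem:action}(c), $R$ maps an open disk in $\F$ onto an open disk in $\F$. Therefore
\begin{equation}\label{eq:hull}
R^{-1}(\Jh)\subset\Jh .
\end{equation}
In the rest of Section~\ref{sec:degrees} we assume that $R$ does not have potential good reduction. For $x_0\in\HB$ we write $x_i=R^i(x_0)$. We first study points of local degree $d$. Part (a) below is well known; compare the treatment of total ramification in \cite{Fab13}.

\begin{lemma}\label{lem:total}
Let $x_0\in\HB$ satisfy $\deg_Rx_0=d$.
\begin{enumerate}[(a)]
\item The function $\deg_R$ is non-increasing along every segment starting at $x_0$.
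\item If $x_1\in\Jh$, then $[x_0,x_1]$ contains a fixed point $p$, and $\deg_Rx_1\leq\deg_Rp\leq d-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $x_0$ is the only preimage of $x_1$.

(a). Let $y\in[x_0,x)$ and $v=\dir{yx}$. Then $R(\D(v))$ omits $x_1$, so $s_R(v)=0$. By Lemma~\ref{lem:action},
\[
\deg_Rx\leq R^*\delta_{R(x)}(\D(v))\leq\deg_Rv\leq\deg_Ry .
\]

(b). No fixed point in $\HB$ has local degree $d$. Hence $x_1\neq x_0$, and in view of (a) we only need to find $p$. The continuous self-map $r_{[x_0,x_1]}\circ R$ of $[x_0,x_1]$ has a fixed point $p$, and $p\neq x_0$. Suppose that $R(p)\neq p$. Then the disk $D'=\D(\dir{pR(p)})$ is disjoint from $[x_0,x_1]$, and
\[
p\in[x_1,R(p)]\subset R([x_0,p]).
\]
Choose $m\in[x_0,p)$ with $R(m)=p$. The disk $D=\D(\dir{mp})$ contains $x_1$ and $D'$, but not $x_0$. So $R(D)$ omits $x_1$, and is an open disk with boundary point $p$. As it contains $R(p)$, we have $R(D)=D'\subset D$. Lemma~\ref{lem:omit} gives $D\subset\F$, contradicting $x_1\in\Jh$.
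\end{proof}

\begin{lemma}\label{lem:return}
Let $d\geq3$ and $k\geq1$. Suppose that $x_0,\dots,x_k\in\Jh\cap\HB$ and $\deg_Rx_0=\deg_Rx_k=d$. Then $\deg_Rx_i\leq d-2$ for some $0<i<k$.
\end{lemma}

\begin{proof}
Suppose not. Then $x_0,\dots,x_k$ all lie in $X=\{x\in\HB:\deg_Rx\geq d-1\}$. By Lemma~\ref{lem:total}, $X$ is connected and contains a fixed point $p$ of local degree $d-1$. Since $2(d-1)>d$, the map $R$ is injective on $X$. By Lemma~\ref{lem:action}(b), for each $x\in X$ it maps $[p,x]$ homeomorphically onto $[p,R(x)]$ and multiplies lengths by at least $2$.

Let $c$ be the common point of $[p,x_0]$, $[p,x_k]$ and $[x_0,x_k]$. By Lemma~\ref{lem:total}(a) we have $\deg_Rc=d$, so $\ell=\varrho(p,c)$ is positive. Since $\varrho(p,x_0)\geq\ell$, we have $\varrho(p,x_i)>\ell$ for $1\leq i\leq k$. For these $i$, let $c_i$ be the point of $(p,x_i)$ at distance $\ell$ from $p$, and put $D_i=\D(\dir{c_ix_i})$. Note that $c_k=c$.

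Every point of $D_i\cap\HB$ is at distance greater than $\ell$ from $p$, so $c\notin D_i$. Hence $R(D_i)$ omits $R(c)$. It is therefore the open disk with boundary point $R(c_i)$ that contains $R(x_i)$, and this disk does not contain $p$. For $i<k$ we have $R(c_i)\in(c_{i+1},x_{i+1}]$, so $R(D_i)\subset D_{i+1}$. Since $c_k=c\in[p,x_0]$, we also have $R(c_k)\in(c_1,x_1]$, so $R(D_k)\subset D_1$. Thus $R^k(D_1)\subset D_1$. Lemma~\ref{lem:omit} gives $D_1\subset\F$, contradicting $x_1\in\Jh$.
\end{proof}

\begin{prop}\label{prop:degree}
If $x_0\in\HB$ and $R^n(x_0)\in\Jh$, then $\deg_{R^n}x_0\leq\frac32\kappa^n$.
\end{prop}

\begin{proof}
By \eqref{eq:hull}, all of $x_0,\dots,x_n$ lie in $\Jh$. Consider the product $\deg_{R^n}x_0=\prod_{i<n}\deg_Rx_i$. If $d=2$, no two consecutive factors equal $2$, by Lemma~\ref{lem:total}(b). So the product is at most $2^{(n+1)/2}\leq\frac32\kappa^n$. If $d\geq3$, then by Lemma~\ref{lem:return} any two factors equal to $d$ are separated by a factor that is at most $d-2$. Since $d(d-2)<(d-1)^2$, the product is at most $d(d-1)^{n-1}\leq\frac32\kappa^n$.
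\end{proof}

\subsection{Equidistribution of repelling points}\label{sec:repelling}

The bound in Theorem~\ref{thm:count} does not depend on $\alpha$. This lets us adapt $\alpha$ to the sector being measured.

\begin{restate}{thm:equi}
For every sector $A$ and every $n\geq1$ we have $|\sigma_{R^n}(A)-d^n\nu_R(A)|\leq\frac32\kappa^n+10dn^2$. In particular $d^{-n}\sigma_{R^n}\to\nu_R$ weakly.
\end{restate}

\begin{proof}
If $R$ has potential good reduction, the single point of $\J$ is the only repelling periodic point, and $\sigma_{R^n}=d^n\nu_R$. Assume otherwise. Put $S=R^n$ and let $A$ be a sector at $\alpha$. Note that $A$ is open or closed.

If $\alpha\in\PK$, then $A$ or its complement is contained in $\{\alpha\}$. Since $\sigma_S(\{\alpha\})\leq1$ and $\nu_R(\{\alpha\})=0$, the estimate follows from Theorem~\ref{thm:count}. If $\alpha\notin\Jh$, then $\J$ lies in one component of $\PB\smallsetminus\{\alpha\}$, so $A$ contains all of $\J$ or none of it. Both measures are supported on $\J$, and Theorem~\ref{thm:count} again suffices.

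Now let $\alpha\in\Jh\cap\HB$, and put $\varphi(y)=S^*\delta_y(A)$. By Theorem~\ref{thm:bot} and the identity $S^*\nu_R=d^n\nu_R$,
\begin{equation}\label{eq:osc}
\tau^\alpha_S(A)-d^n\nu_R(A)=\int\big(\varphi(\alpha)-\varphi(y)\big)\,d\nu_R(y).
\end{equation}
Let $V$ be the set of directions $v$ at $\alpha$ with $\D(v)\subset A$. By Lemma~\ref{lem:action}(c),
\[
\varphi=\sum_{v\in V}s_S(v)+\sum_{v\in V}(\deg_Sv)\,\mathbf 1_{\D(S(v))}+\mathbf 1_A(\alpha)(\deg_S\alpha)\,\mathbf 1_{\{S(\alpha)\}} .
\]
The first sum is a finite constant. By Lemma~\ref{lem:action}(a), the remaining terms together take values in $[0,\deg_S\alpha]$. Moreover, $\varphi$ is constant on each component of $\PB\smallsetminus\{S(\alpha)\}$.

If $S(\alpha)\notin\Jh$, then $\varphi$ is constant on the connected set $\Jh$, and \eqref{eq:osc} vanishes. If $S(\alpha)\in\Jh$, then \eqref{eq:osc} has absolute value at most $\deg_S\alpha\leq\frac32\kappa^n$, by Proposition~\ref{prop:degree}. Adding the bound of Theorem~\ref{thm:count} gives the estimate.

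It remains to deduce weak convergence. Two open disks are nested, disjoint, or cover $\PB$. Hence the constants and the indicator functions of open disks span an algebra. Since open disks generate the topology of the compact space $\PB$, every continuous function is a uniform limit of elements of this algebra. The measures $d^{-n}\sigma_{R^n}$ have bounded mass, and converge to $\nu_R$ on the algebra by the estimate. So they converge weakly.
\end{proof}

\begin{ex}\label{ex:sharp}
Let $0<|a|<1$. For $d\geq3$, the polynomial $z^{d-1}+az^d$ fixes $\beta$ with local degree $d-1$. For $d=2$, the map $a(z+1/z)$ exchanges $\beta$ and $\zeta(0,|a|)$, with local degrees $2$ and $1$ respectively. In both cases $\beta$ is a Julia point that is not a fixed point of local degree $d$. So the map does not have potential good reduction, and $\nu_R(\{\beta\})=0$. Hence, for all even $n$,
\[
\sigma_{R^n}(\{\beta\})-d^n\nu_R(\{\beta\})=\kappa^n .
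\]
\end{ex}

\subsection{Refinements}\label{sec:refine}

\paragraph{Points of exact period.}
Points of small period can carry large weights in $\sigma_{R^n}$. Proposition~\ref{prop:degree} keeps these weights under control.

\begin{restate}{thm:exact}
If $R$ does not have potential good reduction, then $d^{-n}\sigma_n^*\to\nu_R$ weakly, and $\sigma_n^*\neq0$ for all $n\geq N(d)$.
\end{restate}

\begin{proof}
Let $x\in\rf(R^n)$ have exact period $m<n$, so that $m\leq n/2$. Then $x\in\rf(R^m)$, and
\[
\deg_{R^n}x=(\deg_{R^{n-m}}x)(\deg_{R^m}x)\leq\tfrac32\kappa^{n-m}\deg_{R^m}x .
\]
For $x\in\HB$ this is Proposition~\ref{prop:degree}, and for $x\in\PK$ all these degrees equal $1$. By Theorem~\ref{thm:count},
\[
\|\sigma_{R^n}-\sigma^*_n\|\leq\tfrac32\sum_{1\leq m\leq n/2}\kappa^{n-m}(d^m+10dm^2)\leq C_d\,(d\kappa)^{n/2},
\]
where $C_d$ depends only on $d$. Since $\kappa<d$, the convergence follows from Theorem~\ref{thm:equi}. Moreover $\sigma_n^*(\PB)\geq d^n-10dn^2-C_d(d\kappa)^{n/2}$, which is positive once $n$ is large in terms of $d$.
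\end{proof}

\paragraph{Rational functions with negative Lyapunov exponent.}
The spherical derivative $\|R'\|$ is a continuous function $\PB\to[0,\infty)$. Its product along a cycle in $\PK$ is the absolute value of the multiplier. By definition $L(R)=\int\log\|R'\|\,d\nu_R$; see \cite{FRL26}.

\begin{restate}{thm:lyap}
If $L(R)<0$, then $\sigma_{R^n}(\PK)=o(d^n)$, and the restrictions of $d^{-n}\sigma_{R^n}$ to $\HB$ converge weakly to $\nu_R$.
\end{restate}

\begin{proof}
Let $\mu_n$ be the restriction of $d^{-n}\sigma_{R^n}$ to $\PK$. It is $R$-invariant. By monotone convergence, there is $M$ such that the continuous function $h=\max\{\log\|R'\|,-M\}$ satisfies $\int h\,d\nu_R<0$. Since $\mu_n$ is carried by repelling cycles in $\PK$, we have $\int h\,d\mu_n\geq0$.

Let $\mu$ be a weak cluster point of $(\mu_n)$. It is invariant, and $0\leq\mu\leq\nu_R$ by Theorem~\ref{thm:equi}. By ergodicity $\mu=c\,\nu_R$ for some $c\geq0$, and $\int h\,d\mu\geq0$ forces $c=0$. By weak compactness $\mu_n\to0$. Both assertions now follow, the second by Theorem~\ref{thm:equi}.
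\end{proof}

\paragraph{Rational functions over a discretely valued field.}
Suppose that the coefficients of $R$ lie in a subfield $F\subset K$ with $|F^\times|$ discrete in $\mathbb R_{>0}$. Discreteness is preserved by finite extensions, so we may assume that the zeros and poles of $R$ lie in $\mathbb P^1(F)$. The group $G=\{r>0:r^{d!}\in|F^\times|\}$ is also discrete. Put
\[
\T=\{\zeta(a,r):a\in F,\ r>0\},\qquad\Lambda=\{\zeta(a,r):a\in F,\ r\in G\}.
\]
The set $\T$ is connected, and contains the open segment between any two points of $\mathbb P^1(F)$.

\begin{lemma}\label{lem:lattice}
With this notation:
\begin{enumerate}[(a)]
\item $R(\T)\subset\T$ and $R(\Lambda)\subset\Lambda$;
\item $\Lambda$ contains the branch points of $\T$ and the base points of the exits tangent to $\T$;
\item $\Sigma_k\subset\T$ for all $k$, and $\Lambda\cap\Sigma_0$ is finite.
\end{enumerate}
\end{lemma}

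\begin{proof}
(a). Let $x=\zeta(a,r)$ with $a\in F$ and $r>0$. Write $R=f/g$, where $f=\sum f_i(z-a)^i$ and $g=\sum g_i(z-a)^i$ lie in $F[z]$ and have degree at most $d$. Choose $k$ maximizing $|g_k|r^k$, and put $b=f_k/g_k\in F$. For $c\in K$, the $k$-th coefficient of $f-cg$ is $(b-c)g_k$, so $|f-cg|_x\geq|b-c|\,|g|_x$. With the ultrametric inequality this yields
\[
|f-cg|_x=\max\{|f-bg|_x,\ |b-c|\,|g|_x\}.
\]
Therefore $R(x)=\zeta(b,s)$ with $s=|f_j-bg_j|\,|g_k|^{-1}r^{j-k}$, where $j\neq k$ maximizes $|f_j-bg_j|r^j$. If $r\in G$, then $s\in G$.

(b). Suppose that $r\notin G$. No $a'\in F$ has $|a'-a|=r$, so the only directions at $x$ tangent to $\T$ are $\dir{xa}$ and $\dir{x\infty}$. The maximizing indices $k$ and $j$ above are unique, since a tie would give $r^m\in|F^\times|$ for some $1\leq m\leq d$. So on an annulus $r-\varepsilon<|z-a|<r+\varepsilon$ we have $R-b=C(z-a)^{j-k}(1+h)$, with $C\in K^\times$ and $h$ analytic with $|h|<1$. Hence $\deg_R\zeta(a,r')=|j-k|$ for all $r'$ near $r$. By Lemma~\ref{lem:action}(b), neither $\dir{xa}$ nor $\dir{x\infty}$ is an exit.

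(c). Let $z\in Z$. By Lemma~\ref{lem:action}(a), two distinct directions at $z$ map to $\dir{\beta0}$ and $\dir{\beta\infty}$. By Lemma~\ref{lem:action}(c), their disks contain a zero and a pole of $R$ respectively. So $z\in\T$. Thus $\Sigma_0\subset\T$, and then $\Sigma_k\subset\T$ by (a) and the construction of $\Sigma_k$. Finally, $\Sigma_0$ is a finite union of segments $[\zeta(a,r),\zeta(a,r')]$ with $0<r\leq r'$, and $G\cap[r,r']$ is finite.
\end{proof}

\begin{prop}\label{prop:finite}
Under these assumptions, $R$ has only finitely many bridges.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:visit}, each cycle of bridges contains a direction $v$ tangent to $\Sigma_0$. Let $x$ be its base point and $q$ its period. By Lemma~\ref{lem:lattice}, the whole cycle is tangent to $\T$. Only finitely many directions are tangent to $\Sigma_0$ at points of $\Lambda\cap\Sigma_0$, so it suffices to show that $x\in\Lambda$.

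If $v$ is ramified, its cycle contains an exit, whose base point lies in $\Lambda$. Then $x\in\Lambda$ by forward invariance.

Otherwise $x$ is an indifferent fixed point of $S=R^q$ in $\J$. Take a direction $w$ at $x$ as in Proposition~\ref{prop:julia}, and let $0\leq i<q$ be least with $R^{i+1}(\D(w))=\PB$. Then $R^i(\D(w))=\D(R^i(w))$ meets $Z$, so $R^i(w)$ is tangent to $\T$. Hence $S(w)$, $S^2(w)$ and $S^3(w)$ are tangent to $\T$. They are distinct, because $S$ permutes the directions at $x$ and $w$ is not periodic. So $x$ is a branch point of $\T$, and lies in $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:discrete}]
(a). Let $U$ be an indifferent component that is not a disk. Then $U$ has at least two boundary points. Let $x$ be one of them, and let $v$ be the direction at $x$ with $U\subset\D(v)$. The disk $\D(v)$ contains the other boundary points, so it meets $\J$. Some iterate of $R$ fixes $x$ and maps $U$ onto itself with degree one. Since $(x,y]\subset U$ for every $y\in U$, this iterate fixes $v$ with degree one. So $v$ is a bridge. It determines $U$, as the only Fatou component containing a segment $(x,y]$ with $\dir{xy}=v$. Now apply Proposition~\ref{prop:finite}.

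(b). By Lemma~\ref{lem:Q} and Proposition~\ref{prop:finite}, $\#Q_n^\alpha$ is bounded independently of $n$ and $\alpha$, and $\bigcup_nQ_n^\beta$ is finite. Consider the periodic points $x$ that arise in Lemma~\ref{lem:I} as $n$ varies. Cases (a) and (b) of that lemma allow only finitely many. In case (c), Lemma~\ref{lem:lattice} shows that the orbit of $x$ lies in $\Lambda$ and meets the finite set $\Lambda\cap\Sigma_0$. This again allows only finitely many. Each point of $I_n^\beta$ is the midpoint between two points of the orbit of such an $x$. So $\bigcup_nI^\beta_n$ is finite, and \eqref{eq:tv} gives the uniform bound.

By \eqref{eq:top} and Lemma~\ref{lem:fixed}, a point $x\in\bigcup_mQ_m^\beta$ lies in $Q_n^\beta$ exactly when the period of $\dir{x\beta}$ divides $n$. A point $y\in\bigcup_mI_m^\beta$ lies in $I^\beta_n$ exactly when the period of $y$ divides $n$ and the period of $\dir{y\beta}$ does not. The last condition is void if $y=\beta$ or if $\dir{y\beta}$ is not periodic; otherwise the second period is a multiple of the first. So \eqref{eq:mass} gives integers $c_q$, almost all zero, with
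\[
\sigma_{R^n}(\PB)-d^n=\sum_{q\mid n}c_q\qquad\text{for all }n\geq1 .
\]
The right side is periodic in $n$.

(c). Let $\mathcal Z(t)$ be the series on the left in the statement. The last display gives
\[
(1-dt)\mathcal Z(t)=\prod_q(1-t^q)^{m_q},\qquad m_q=-c_q/q .
\]
On the other hand, grouping the repelling periodic points into cycles $C$ gives
\[
\mathcal Z(t)=\prod_C\Big(1-t^{\#C}\prod_{x\in C}\deg_Rx\Big)^{-1}\in1+t\,\mathbb Z[[t]].
\]
If $m_1,\dots,m_{q-1}$ are integers, then $\prod_{j\geq q}(1-t^j)^{m_j}=1-m_qt^q+\cdots$ has integer coefficients. By induction every $m_q$ is an integer.
\end{proof}

\end{document}
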